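\documentclass[a4paper]{amsart}

\usepackage{amsfonts,amssymb,amsmath,a4wide}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\hh}{\mathfrak h}
\newcommand{\D}{\mathcal D}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\DeclareMathOperator{\med}{med}

\begin{document}
\title[Rational functions of $q$-Racah type and dynamic ASEP]{Rational functions of $q$-Racah type and the large-scale behaviour of dynamic ASEP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the large-scale behaviour of dynamic ASEP for fixed $q$, arbitrary initial states and arbitrary bounded site capacities. The starting point is that the multivariate rational functions of $q$-Racah type of Groenevelt and Wagenaar give Markov kernels for special values of their parameters. A limit of these kernels maps ASEP to dynamic ASEP. Using this, we prove that the height function of dynamic ASEP is the median of its preferred level and the height functions of two ASEPs with opposite drifts, up to an error whose mean is bounded by a constant depending only on $q$. For capacity one this gives the hydrodynamic limit and convergence to a truncated KPZ fixed point. Furthermore, we classify the stationary measures and prove convergence from every initial state. As an application of the kernels, we show that dynamic ASEP on a segment has cutoff for every capacity, and that for capacity one the cutoff profile is given by the GOE Tracy--Widom distribution.
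\end{abstract}
\maketitle

\section{Introduction}
Quantum algebras and their special functions are a rich source of interacting particle systems with a Markov duality (see e.g.\ \cite{CGRS,GWdyn}). A central example is the dynamic asymmetric simple exclusion process (dynamic ASEP), introduced by Borodin \cite{Bo}. Its state is a height function $h\colon\Z\to\Z$ with steps $\pm1$. A local minimum or maximum is flipped,
\[
h_k\mapsto h_k\pm2\qquad\text{at rate}\qquad \frac{q^{h_k-\rho}+q^{\rho-h_k}}{q^{h_k\pm1-\rho}+q^{\rho-h_k\mp1}},
\]
where $0<q<1$. These rates push the height function towards the level $\rho$. For $\rho\to\infty$ one gets the ordinary ASEP growing upwards, and for $\rho\to-\infty$ the one growing downwards. Groenevelt and Wagenaar \cite{GWdyn} extended the process to sites with arbitrary capacities $N_k$. In \cite{GW} they showed that two such processes are dual to each other, with multivariate rational functions of $q$-Racah type as duality functions.\\

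One purpose of such dualities is to find out how the process behaves on large scales. Borodin computed averages of a family of observables for the step initial state and found, unexpectedly, that after normalization they do not depend on $\rho$. He used this for one-point asymptotics in the symmetric case, see also \cite{Ag}. Borodin and Corwin \cite{BC} proved a duality with ASEP and found a stationary measure. Corwin, Ghosal and Matetski \cite{CGM} obtained a Gaussian limit for $q\to1$, and Kuan and Zhou \cite{KZ} obtained one-point Tracy--Widom asymptotics. Hydrodynamic limits of a related diffusion model are the subject of \cite{RW}. However, for fixed $q$ and general initial states, not even a law of large numbers seems to be available. The difficulty is that duality gives exponential moments of the height, and these are dominated by rare events.

In this paper we get around this by turning a duality function into a Markov kernel, so that it transports probability distributions instead of moments. This leads to the following result. Start dynamic ASEP $h$ and the two ordinary ASEPs $H^+$ and $H^-$, growing upwards and downwards, from the same state, and drive them by the same Poisson clocks. Then
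\begin{equation}\label{eq:intro}
\E\,\Big|h_k(t)-\med\big(H_k^-(t),\,\rho,\,H_k^+(t)\big)\Big|\ \le\ 2+\frac{2\log 7}{\log(1/q)},
\end{equation}
where $\med$ denotes the median. The bound holds for all positions, times, levels, initial states and bounded capacities. Consequently, any limit theorem for finitely many heights of $H^\pm$, on any diverging scale, gives one for dynamic ASEP.\\

We also describe the approach to equilibrium. On $\Z$, we find all stationary measures and their domains of attraction. On a segment with both ends at the level $\rho$, we prove cutoff for every capacity. For $2n$ sites of capacity one, the worst-case total variation distance $d_n$ to equilibrium satisfies
\begin{equation}\label{eq:introcutoff}
\lim_{n\to\infty}d_n\Big(\frac{2(n+sn^{1/3})}{q^{-1}-q}\Big)=1-F_{\mathrm{GOE}}(2^{2/3}s),\qquad s\in\R.
\end{equation}
For comparison, ASEP on the same segment needs twice as much time \cite{LL} and has a GUE profile \cite{BN}. GSE and GOE profiles were found for ASEP with one open boundary in \cite{HS}.\\

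The paper is built up as follows. In section \ref{sec:kernel} we construct the Markov kernel and show that it essentially truncates a height function at the level $\rho$. In section \ref{sec:median} we prove \eqref{eq:intro} and derive the scaling limits. Section \ref{sec:stationary} deals with stationary measures, and in section \ref{sec:cutoff} we prove cutoff. Known limit theorems for ASEP are used only in subsection \ref{subsec:limits} and for the profile \eqref{eq:introcutoff}.

\subsection{Preliminaries \& notations}
We fix $0<q<1$ and write
\[
\gamma=q^{-1}-q,\qquad [n]=\frac{q^{-n}-q^{n}}{\gamma}.
\]
For $\rho\in\R$, let
\[
f_\rho(x)=q^{x-\rho}+q^{\rho-x},\qquad \zeta(x)=\zeta_\rho(x)=q^{x-\rho}-q^{\rho-x},
\]
and put $f_{\pm\infty}(x)=q^{\pm x}$. The function $\zeta$ is decreasing, with
\begin{equation}\label{eq:zetastep}
\zeta(x-1)-\zeta(x+1)=\gamma f_\rho(x)\ge2\gamma.
\end{equation}
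If $f$ and $F$ are linear combinations of $q^x$ and $q^{-x}$, then
\begin{align}
[m]f(x-n)+[n]f(x+m)&=[m+n]f(x),\label{eq:id1}\\
f(x+n)F(y)-f(x)F(y+n)&=[n]W(y-x),\label{eq:id2}
\end{align}
where $W(u)=f(1)F(u)-f(0)F(u+1)$. By linearity it is enough to check this for $q^{\pm x}$.\\

Let $(N_k)_{k\in\Z}$ be a bounded sequence of positive integers, the capacities of the sites. Define $X_k$ by $X_0=0$ and $X_k-X_{k-1}=N_k$. The state space is
\[
\Om=\big\{h\in\Z^\Z:\ h_k\equiv X_k \bmod 2,\ \ |h_k-h_{k-1}|\le N_k\big\}.
\]
Site $k$ carries $y_k=\frac12(N_k+h_k-h_{k-1})$ particles and $z_k=N_k-y_k$ holes, and $h_k$ lives on the \emph{bond} $k$ between the sites $k$ and $k+1$. Let $\rho\in[-\infty,\infty]$ and $f=f_\rho$. In the \emph{process with level $\rho$}, the height $h_k$ jumps to $h_k\pm2$ at rate $r_k^\pm$, where
\begin{equation}\label{eq:rates}
r_k^+=[z_k][y_{k+1}]\frac{f(h_k-y_k)f(h_k-z_{k+1})}{f(h_k)f(h_k+1)},\qquad
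r_k^-=[y_k][z_{k+1}]\frac{f(h_k+z_k)f(h_k+y_{k+1})}{f(h_k)f(h_k-1)}.
\end{equation}
For $\rho\in\R$ this is the dynamic ASEP of \cite{GWdyn}. For $\rho=\pm\infty$ it is the generalized ASEP of \cite{CGRS}, whose rates do not depend on the height. We write $L_k^\rho$ for the generator of the jumps at bond $k$. The rates are invariant under a common shift of $h$ and $\rho$, and the dynamics is invariant under the reflection $(h,\rho)\mapsto(-h,-\rho)$. A bond is \emph{frozen} if its rates are replaced by $0$.

By \eqref{eq:id1}, all rates are at most $\bar r=q^{-1}\max_k[N_k]^2$. For each bond $k$ and each sign we take an independent Poisson process of points $(t,U)$ in $(0,\infty)\times(0,\bar r)$, and we perform the jump at time $t$ if $U\le r_k^\pm$. Up to any time there are bonds without points arbitrarily far to the left and to the right, and the evolution between two such bonds depends only on the initial heights between them. So this defines the processes for all levels and initial states at once. We call this the \emph{basic coupling}.

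Finally, the \emph{wedge} is the state $h_k=|X_k|$, and $\Om_0$ is the countable set of states that differ from the wedge at finitely many bonds. Every $h\in\Om_0$ satisfies $h_k\ge|X_k|$. Starting in $\Om_0$, only finitely many bonds move in a finite time.

\section{A Markov kernel of $q$-Racah type}\label{sec:kernel}
In this section we construct a Markov kernel $\La$ on $\Om_0$ which intertwines two processes with different levels, in the sense of \cite{RP,DF}. Throughout, we fix $\rho\in\R$ and $d\in\Z_{\ge0}\cup\{\infty\}$, and we put
\[
\rho'=\rho+d,\qquad f=f_\rho,\qquad F=f_{\rho'}.
\]
The function $W$ in \eqref{eq:id2} is then
\[
W(u)=\gamma^2[d-u]\quad\text{if }d<\infty,\qquad W(u)=\gamma q^{\rho+u}\quad\text{if }d=\infty.
\]

\subsection{The kernel for capacity one}
Assume first that all $N_k=1$. For $H,g\in\Om_0$ and a bond $j$, define the integers
\[
a=\frac{g_j+j}2,\quad b=\frac{g_j-j}2,\quad A=\frac{H_j+j}2,\quad B=\frac{H_j-j}2,\quad m=\frac{H_j+g_j}2,\quad u=\frac{H_j-g_j}2.
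\]
Going from $j$ to $j+1$, an up step of $g$ raises $a$ by one and a down step lowers $b$ by one. The same holds for $H$, $A$ and $B$. In particular, $B\ge1$ if $H$ steps down. Depending on the two steps, we define $p_j$ by
\begin{equation}\label{eq:table}
\renewcommand{\arraystretch}{2.3}
\begin{array}{c|cc}
 & g\text{ up} & g\text{ down}\\ \hline
H\text{ up} & \dfrac{f(a)F(m)}{f(g_j)F(A)} & \dfrac{[b]W(u)}{f(g_j)F(A)}\\
H\text{ down} & \dfrac{f(a)[u]}{f(g_j)[B]} & \dfrac{[b]f(m)}{f(g_j)[B]}
\end{array}
\end{equation}
and we set $\La(H,g)=\prod_{j\in\Z}p_j$. All but finitely many factors are equal to $1$.

\begin{lemma}\label{lem:moments}
For $H\in\Om_0$, $\La(H,\cdot)$ is a probability measure on $\{g\in\Om_0: g\le H\}$. For every bond $j$ and $n\ge0$,
\begin{equation}\label{eq:moments}
\sum_g\La(H,g)\prod_{i=0}^{n-1}[b-i]f(a+i)=\prod_{i=0}^{n-1}\frac{f(i)}{F(i)}\,[B-i]F(A+i).
\end{equation}
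\end{lemma}
\begin{proof}
Since $m=A+b=a+B$ and $u=A-a=B-b$, the identities \eqref{eq:id2} and \eqref{eq:id1} give
\begin{equation}\label{eq:rowsums}
\begin{split}
f(a+n)F(m)+[b-n]W(u)&=f(g_j)F(A+n),\\
f(a+n)[u]+[b-n]f(m)&=f(g_j)[B-n].
\end{split}
\end{equation}
For $n=0$ this says that both rows of \eqref{eq:table} sum to $1$. Start far to the left with $g_j=H_j=|j|$, and generate $g$ from left to right with the weights $p_j$. The factors $[b]$, $[u]$ and $W(u)$ vanish at $b=0$, $u=0$ and $u=d$ respectively. Hence we never leave the region $b\ge0$, $0\le u\le d$, and there all weights are nonnegative. So we obtain a Markov chain with $|j|\le g_j\le H_j$, whose law is $\La(H,\cdot)$.

Let $\psi(a,b)$ be the product on the left of \eqref{eq:moments}. Then
\[
f(a)\psi(a+1,b)=f(a+n)\psi(a,b),\qquad [b]\psi(a,b-1)=[b-n]\psi(a,b).
\]
By \eqref{eq:rowsums}, one step of the chain multiplies the mean of $\psi$ by $F(A+n)/F(A)$ if $H$ steps up, and by $[B-n]/[B]$ if $H$ steps down. The right-hand side of \eqref{eq:moments} is multiplied by the same factors. Far to the left we have $a=A=0$ and $b=B$, so there the two sides agree.
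\end{proof}

We view generators and kernels as matrices indexed by $\Om_0$. The next proposition shows that $\La$ intertwines the generators bond by bond.

\begin{proposition}\label{prop:local}
If all $N_k=1$, then $L_j^{\rho'}\La=\La L_j^\rho$ for every $j\in\Z$.
\end{proposition}
\begin{proof}
Fix $H$ and $g$ outside the bond $j$. Let $P=H_{j-1}$ and $p=g_{j-1}$, and let $m$ and $u$ refer to the bond $j-1$. Each entry of \eqref{eq:table} contains one of the \emph{face weights} $F(m)$, $W(u)$, $[u]$, $f(m)$. The product of the factors $f(a)$, $[b]$, $F(A)$, $[B]$ does not change if an up step and a down step are interchanged. Therefore
\[
\La(H,g)=K\,\frac{G(H,g)}{f(g_j)},
\]
where $K$ does not depend on $H_j$ and $g_j$, and $G$ is the product of the two face weights between $j-1$ and $j+1$.

If a path has a corner at $j$, we denote the flipped path by a star. The rate of this flip is $F(H_j)/F(P)$ for $H$ and $f(g_j)/f(p)$ for $g$. Thus
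\begin{equation}\label{eq:twosides}
\begin{split}
(L_j^{\rho'}\La)(H,g)&=\frac{KF(H_j)}{F(P)f(g_j)}\big(G(H^*,g)-G(H,g)\big),\\
(\La L_j^{\rho})(H,g)&=\frac{K}{f(p)}\big(G(H,g^*)-G(H,g)\big),
\end{split}
\end{equation}
where the first line is $0$ if $H$ has no corner at $j$, and the second is $0$ if $g$ has none. Writing the two steps of a path as signs, the values of $G$ that we need are
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccc}
H\ \backslash\ g & {+}{+} & {-}{-} & {-}{+} & {+}{-}\\ \hline
{+}{+} & & & W(u)F(m) & F(m)W(u)\\
{-}{-} & & & f(m)[u] & [u]f(m)\\
{-}{+} & [u]F(m) & f(m)W(u) & f(m)F(m-1) & [u]W(u-1)\\
{+}{-} & F(m)[u] & W(u)f(m) & W(u)[u+1] & F(m)f(m+1)
\end{array}
\]
If only one of the paths has a corner, flipping it does not change $G$, so both lines of \eqref{eq:twosides} vanish. If both have a corner, we use four instances of \eqref{eq:id2},
\begin{align*}
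f(m)F(m-1)-[u]W(u-1)&=f(p)F(P-1), & f(m+1)F(m)-[u+1]W(u)&=f(p)F(P+1),\\
f(m)F(m-1)-[u+1]W(u)&=f(p-1)F(P), & f(m+1)F(m)-[u]W(u-1)&=f(p+1)F(P).
\end{align*}
They show that both lines equal $-KF(H_j)$ if the two corners are of the same kind, and $KF(H_j)$ otherwise.
\end{proof}

\begin{remark}\label{rem:Rr} The kernel $\La$ is related to earlier work in several ways.
\begin{itemize}
\item For $d<\infty$ it is a special case of the multivariate rational function $R_\mathrm{r}$ of \cite{GW}. Indeed, for $N=1$ and real $v$, the overlap coefficient defined there is
\[
R_\mathrm{r}(x,y;s,t,v,1;q)=1+\sigma\tau\, q^{-\sigma s-\tau t-v-1},\qquad \sigma=2x-1,\quad\tau=2y-1.
\]
Take $s=H_j-\rho'$, $t=g_j-\rho$ and $v=-d-1$, and let $\sigma,\tau$ be the steps of $H$ and $g$. Then $R_\mathrm{r}$ is our face weight times $q^{(d-\sigma s-\tau t)/2}\gamma^{(\tau-\sigma)/2}$. The product of these extra factors over a segment depends only on the heights at its ends. Hence, for paths that agree with the wedge outside a given segment,
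\[
\La(H,g)=\text{const}\cdot R_\mathrm{r}(\vec x,\vec y)\prod_j\frac1{f(g_j)},
\]
where $\vec x$ and $\vec y$ are the particle configurations of $H$ and $g$. The last product is the reversible measure of the process. So Proposition \ref{prop:local} is a form of the duality in \cite{GW}, and the new point is the positivity.
\item Face weights that intertwine path representations of the Temperley--Lieb algebra go back to Baxter's vertex-face correspondence and to Ocneanu's cells, see \cite{Ro}.
\item The products in \eqref{eq:moments} are the one-point observables of \cite{Bo,BC}. The case $d=\infty$ explains why their normalized averages do not depend on $\rho$.
\end{itemize}
\end{remark}

\subsection{General capacities}
We pass to general capacities by fusion, in the probabilistic form used in \cite{CoPe,Ku}. Objects for capacity one now get a hat. Let $\Theta$ be the deterministic kernel from $\widehat\Om_0$ to $\Om_0$ which sends $\hat h$ to $(\hat h_{X_k})_{k\in\Z}$. In the other direction, let $\Pi_\rho(h,\cdot)$ be the following law on the paths $\hat h$ with $\hat h_{X_k}=h_k$ for all $k$. The pieces on the blocks $[X_{k-1},X_k]$ are independent, and each has probability proportional to $\prod_j1/f_\rho(\hat h_j)$. Clearly $\Pi_\rho\Theta=I$.

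\begin{lemma}\label{lem:fusion}
For any level $\rho\in[-\infty,\infty]$ we have
\begin{equation}\label{eq:fusion}
L_k^\rho=[N_k][N_{k+1}]\,\Pi_\rho\,\widehat L^\rho_{X_k}\Theta,\qquad
\Theta\Pi_\rho=\lim_{t\to\infty}\exp\Big(t\sum_{j\notin\{X_k\}}\widehat L_j^\rho\Big).
\end{equation}
\end{lemma}
\begin{proof}
Inside a block the flips form an irreducible finite chain, which is reversible for the weight $\prod_j1/f(\hat h_j)$. This gives the second formula.

Consider paths with $y$ up steps and $z$ down steps that end at height $x$. Generate such a path backwards, choosing the last step to be down or up with probabilities
\begin{equation}\label{eq:laststep}
\frac{[z]f(x-y)}{[y+z]f(x)}\qquad\text{and}\qquad\frac{[y]f(x+z)}{[y+z]f(x)},
\end{equation}
which sum to $1$ by \eqref{eq:id1}. Removing a down step raises $x-y$ by one and fixes $x+z$. Removing an up step lowers $x+z$ by one and fixes $x-y$. Hence the product of the numerators is the same for all paths, and the probability of a path is proportional to $\prod_j1/f(\hat h_j)$. So \eqref{eq:laststep} is the law of the last step of a block under $\Pi_\rho$. Reading the next block from right to left, its first step is up or down with probabilities
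\[
\frac{[y_{k+1}]f(h_k-z_{k+1})}{[N_{k+1}]f(h_k)}\qquad\text{and}\qquad\frac{[z_{k+1}]f(h_k+y_{k+1})}{[N_{k+1}]f(h_k)}.
\]
Multiplying the probability of a corner at $X_k$ by its flip rate $f(h_k)/f(h_k\pm1)$ gives $r_k^\pm/([N_k][N_{k+1}])$, which is the first formula.
\end{proof}

For general capacities we now define $\La=\Pi_{\rho'}\widehat\La\,\Theta$.

\begin{theorem}\label{thm:intertwining}
The matrix $\La$ is a Markov kernel on $\Om_0$, supported on the pairs with $g\le H$. Let $H(t)$ and $g(t)$ be the processes with levels $\rho'$ and $\rho$. If $H(0)\in\Om_0$ and $g(0)$ has law $\La(H(0),\cdot)$, then
\[
\PP\big(g(t)=\cdot\,\big)=\E\,\La(H(t),\cdot\,)\qquad\text{for all }t\ge0.
\]
This remains true if any set of bonds is frozen in both processes.
\end{theorem}
\begin{proof}
The first statement follows from Lemma \ref{lem:moments}. Write $\Pi,\widehat L$ for $\Pi_\rho,\widehat L^\rho_{X_k}$, and use primes for the level $\rho'$. Proposition \ref{prop:local} and the second formula of \eqref{eq:fusion} give $\Theta\Pi'\widehat\La=\widehat\La\Theta\Pi$. Therefore,
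\[
(\Pi'\widehat L'\Theta)\La=\Pi'\widehat L'\widehat\La\Theta=\Pi'\widehat\La\widehat L\Theta=\Pi'(\Theta\Pi'\widehat\La)\widehat L\Theta=\La(\Pi\widehat L\Theta).
\]
By the first formula of \eqref{eq:fusion}, this means $L_k^{\rho'}\La=\La L_k^\rho$. If all but finitely many bonds are frozen, only finitely many states are involved and we can exponentiate. The general case follows by taking a limit, since only finitely many bonds move up to time $t$.
\end{proof}

\subsection{The kernel as a truncation}
From now on we take $d=\infty$, so that $\La$ maps ASEP to dynamic ASEP. The next proposition shows that $\La$ cuts off a height function at the level $\rho$, up to an error with exponential tails.

\begin{proposition}\label{prop:truncation}
Let $H\in\Om_0$ and let $g$ have law $\La(H,\cdot)$. With $\delta=q^{2\rho}$, we have
\begin{align}
\E\,\zeta(g_k)&=(1+\delta)\,q^{H_k-\rho}-q^{\rho-X_k}-q^{\rho+X_k},\label{eq:mean}\\
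\operatorname{Var}\zeta(g_k)&=(q^{-2}-1)(1+\delta)(1-q^{H_k-X_k})(1-q^{H_k+X_k}).\label{eq:var}
\end{align}
Consequently, if $|X_k|\le\rho$, then
\begin{equation}\label{eq:tail}
\E\,q^{-|g_k-\min(H_k,\rho)|}\le 7/q.
\end{equation}
\end{proposition}
\begin{proof}
We use \eqref{eq:moments} at $j=X_k$, where the right-hand side depends only on $H_k$. Note that
\[
\gamma[b-i]f(a+i)=\zeta(j+2i)-\zeta(g_k),\qquad \gamma[B-i]F(A+i)=q^{j+2i}-q^{H_k},
\]
and $f(i)/F(i)=q^{-\rho}(1+\delta q^{-2i})$. Put $P=q^{j-\rho}$, $Y=q^{H_k-\rho}$ and $\psi=\zeta(j)-\zeta(g_k)$. The cases $n=1,2$ become
\begin{align*}
\E\,\psi&=(1+\delta)(P-Y),\\
\E\,\psi\big(\psi+(q^2-1)P-(q^{-2}-1)P^{-1}\big)&=(1+\delta)(1+\delta q^{-2})(P-Y)(q^2P-Y).
\end{align*}
The first equation is \eqref{eq:mean}. Together they give $\operatorname{Var}\psi=(q^{-2}-1)(1+\delta)(P-Y)(P^{-1}-\delta Y)$, which is \eqref{eq:var}.

Now let $|X_k|\le\rho$, so that $\delta\le1$. Then $\eta=\zeta(g_k)-(1+\delta)Y$ satisfies $\E|\eta|\le2+\sqrt2/q$. Put $\mu=\min(H_k,\rho)$. If $g_k>\mu$, then $\mu=\rho$ because $g_k\le H_k$, and
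\[
q^{\mu-g_k}\le1-\zeta(g_k)\le1+|\eta|.
\]
If $g_k\le\mu$, then
\[
q^{g_k-\mu}\le q^{\rho-\mu}\big(1+\zeta(g_k)\big)\le q^{\rho-\mu}\big(1+2Y+|\eta|\big)\le3+|\eta|.
\]
So the left-hand side of \eqref{eq:tail} is at most $5+\sqrt2/q\le7/q$.
\end{proof}

\section{Dynamic ASEP as a median of two ASEPs}\label{sec:median}
The kernel $\La$ only reaches special initial laws, which have essentially no hills above the level $\rho$. In this section we combine it with monotonicity to treat every initial state. Afterwards, we derive the scaling limits.

\subsection{Monotonicity and a linear equation}
\begin{lemma}\label{lem:monotone}
Let $h$ and $h'$ be processes with levels $\rho\le\rho'$ in $[-\infty,\infty]$, in the basic coupling. If $h(0)\le h'(0)$, then $h(t)\le h'(t)$ for all $t$. More generally, the order is preserved on an interval of bonds as long as it holds at the two end bonds, whatever the dynamics of those.
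\end{lemma}
\begin{proof}
Heights at the same bond differ by an even number. So it suffices to show that $h\le h'$ and $h_k=h'_k$ imply that $r_k^+$ is at least as large for $h'$ as for $h$, and $r_k^-$ at most as large.

For $x\le x'$, the ratio $f_\rho(x)/f_\rho(x')$ is nondecreasing in $\rho$, since $f_0$ is log-convex. Hence $r_k^+$ increases and $r_k^-$ decreases with the level. Raising $h_{k-1}$ or $h_{k+1}$ increases $z_k$ or $y_{k+1}$, and decreases $y_k$ or $z_{k+1}$. By \eqref{eq:id1},
\[
[n+1]f(x\pm1)-[n]f(x)=f\big(x\pm(n+1)\big)>0.
\]
Thus $[n]f(h_k-N+n)$ and $[n]f(h_k+N-n)$ both increase with $n$, and the claim follows from \eqref{eq:rates}.
\end{proof}

We also need the duality with one particle, which is known from \cite{BC,GWdyn}. Define
\[
(\D w)_k=[N_{k+1}]w_{k-1}+[N_k]w_{k+1}-[N_k+N_{k+1}]w_k,\qquad e_k=q^{X_k}+q^{-X_k}.
\]
By \eqref{eq:id1}, $\D$ annihilates both sequences $q^{\pm X_k}$. Hence, if $w/e$ is bounded,
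\begin{equation}\label{eq:walk}
(e^{t\D}w)_k=e_k\,\E_k\big[w_{\xi_t}/e_{\xi_t}\big],
\end{equation}
where $\xi$ is the random walk that jumps from $k$ to $k-1$ at rate $[N_{k+1}]e_{k-1}/e_k$ and to $k+1$ at rate $[N_k]e_{k+1}/e_k$.

\begin{lemma}\label{lem:linear}
For $\rho\in\R$ and $h(0)\in\Om$, the sequence $w_k(t)=\E\,\zeta(h_k(t))$ satisfies $w(t)=e^{t\D}w(0)$. For $\rho=\pm\infty$ the same holds for $w_k(t)=\E\,q^{\pm h_k(t)}$. If some bonds are frozen, then $\partial_tw_k=(\D w)_k$ still holds at the other bonds.
\end{lemma}
\begin{proof}
Let $Z_k=\zeta(h_k)$. For capacity one, \eqref{eq:zetastep} shows that $\widehat L_j\widehat Z_j$ equals $-\gamma f(\hat h_j)$ at a local minimum, $\gamma f(\hat h_j)$ at a local maximum and $0$ otherwise. In each case this is $\widehat Z_{j-1}+\widehat Z_{j+1}-[2]\widehat Z_j$. The measure $\Pi_\rho(h,\cdot)$ is stationary for the flips inside the blocks, so there the mean of this expression vanishes. Solving this recurrence, the means of $\widehat Z_{X_k-1}$ and $\widehat Z_{X_k+1}$ are
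\[
\frac{Z_{k-1}+[N_k-1]Z_k}{[N_k]}\qquad\text{and}\qquad\frac{Z_{k+1}+[N_{k+1}-1]Z_k}{[N_{k+1}]}.
\]
Now \eqref{eq:fusion} gives $L_kZ_k=(\D Z)_k$. Multiplying by $\pm q^{\pm\rho}$ and letting $\rho\to\pm\infty$ gives the same identity for $q^{\pm h_k}$. Finally, $|h_k(t)|\le|h_0(t)|+|X_k|$, and the number of jumps of $h_0$ is dominated by a Poisson variable. So $w(t)/e$ is bounded, locally uniformly in $t$. In this class the equation $\partial_tw=\D w$ has a unique solution, as $\D$ is a bounded operator on it.
\end{proof}

\subsection{The median formula}
We are now ready to prove the main result.

\begin{theorem}\label{thm:median}
Let $\rho\in\R$. Let $H^-$, $h$ and $H^+$ be the processes with levels $-\infty$, $\rho$ and $\infty$, started from the same state in $\Om$, in the basic coupling. Then for all $k\in\Z$ and $t\ge0$,
\[
\E\,\Big|h_k(t)-\med\big(H_k^-(t),\,\rho,\,H_k^+(t)\big)\Big|\le2C_q,\qquad C_q=1+\frac{\log7}{\log(1/q)}.
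\]
\end{theorem}
\begin{proof}
The idea is that the basic coupling gives a pathwise inequality, while $\La$ gives the opposite inequality in the mean. By Lemma \ref{lem:monotone} we have $H^-\le h\le H^+$. Therefore, omitting $k$ and $t$,
\[
h-\med(H^-,\rho,H^+)=\big(\max(h,\rho)-\max(H^-,\rho)\big)-\big(\min(H^+,\rho)-\min(h,\rho)\big),
\]
and both brackets are nonnegative. The reflection interchanges them. So it is enough to prove
\begin{equation}\label{eq:onesided}
\E\big[\min(H_k^+(t),\rho)-\min(h_k(t),\rho)\big]\le C_q.
\end{equation}
After renumbering the bonds, and shifting $h$ and $\rho$ by the same integer, we may take $k=0$.

First assume that $h(0)\in\Om_0$ and $\rho\ge0$. Choose $g(0)$ with law $\La(h(0),\cdot)$, independently of the clocks, and run $g$ with level $\rho$ in the basic coupling. Since $g(0)\le h(0)$, we have $g(t)\le h(t)$. By Theorem \ref{thm:intertwining}, the law of $g(t)$ is $\E\,\La(H^+(t),\cdot)$. Under any $\La(H,\cdot)$, the mean of $|g_0-\min(H_0,\rho)|$ is at most $C_q$, by \eqref{eq:tail} and Jensen's inequality. Hence
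\[
\E\min(h_0(t),\rho)\ge\E\min(g_0(t),\rho)\ge\E\min(H_0^+(t),\rho)-C_q,
\]
which is \eqref{eq:onesided}.

Now let $h(0)$ and $\rho$ be arbitrary. For $n\ge1$, let $h^{(n)}$ agree with $h(0)$ on $[-n,n]$ and descend with maximal slope outside this interval. Choose an integer $m$ such that $\rho+2m\ge0$ and $|X_k|-2m\le h_k(0)$ for $|k|\le n$. The state
\[
\max\big(h^{(n)}_k,\ |X_k|-2m\big)
\]
agrees with $h(0)$ on $[-n,n]$. Shifting it and the level by $2m$ brings us in the previous case, so \eqref{eq:onesided} holds for this initial state. Almost surely, for $n$ large the change of initial state does not affect $h_0(t)$ and $H_0^+(t)$. Fatou's lemma finishes the proof.
\end{proof}

\begin{remark}
All steps were done bond by bond. Thus Theorem \ref{thm:median} also holds on a segment, and when the rates at each bond $k$ are multiplied by an arbitrary bounded factor $c_k\ge0$. No integrability is used.
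\end{remark}

\subsection{Hydrodynamic limit and the KPZ fixed point}\label{subsec:limits}
In this subsection all $N_k=1$. The initial state and the level depend on a parameter $\lambda\to\infty$, and heights are interpolated linearly. Suppose that $\lambda^{-1}(h_{\lambda x}(0)-\rho)\to U_0(x)$ for all $x\in\R$. The hydrodynamic limit of ASEP \cite{Re,BGRS}, in Hopf--Lax form, says that $\lambda^{-1}(H^\pm_{\lambda x}(\lambda t)-\rho)$ converges in probability to $U^\pm(t,x)$, where
\[
U^+(t,x)=\min_y\Big(U_0(y)+\frac{\gamma t}2+\frac{(x-y)^2}{2\gamma t}\Big),\qquad
U^-(t,x)=\max_y\Big(U_0(y)-\frac{\gamma t}2-\frac{(x-y)^2}{2\gamma t}\Big).
\]
Together with Theorem \ref{thm:median}, this immediately gives the following.

\begin{corollary}
For $t>0$ and $x\in\R$, $\lambda^{-1}(h_{\lambda x}(\lambda t)-\rho)$ converges in probability to $\med\big(U^-(t,x),0,U^+(t,x)\big)$.
\end{corollary}

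So the profile $U$ moves towards $0$ with speed $\frac\gamma2(1-(\partial_xU)^2)$ and stays there. To describe the fluctuations, define for a height process $H$,
\[
\hh_\lambda[H](t,x)=\lambda^{-1/3}\big(\lambda t-H_{2\lambda^{2/3}x}(2\lambda t/\gamma)\big).
\]
We use the following theorem of Aggarwal, Corwin and Hegde \cite{ACH}, see also \cite{QS}.

\begin{theorem}[\cite{ACH}]\label{thm:ACH}
Let $H$ have level $\infty$. Assume one of the following.
\begin{itemize}
\item[(a)] The initial states are deterministic, $\hh_\lambda[H](0,x)\le C(1+|x|)$, and the hypographs of $\hh_\lambda[H](0,\cdot)$ converge locally to that of an upper semicontinuous function $\hh_0\not\equiv-\infty$.
\item[(b)] $H_0(0)=0$, and the steps of $H(0)$ are independent with mean $m\lambda^{-1/3}$. In this case $\hh_0(x)=\beta(x)-2mx$, where $\beta$ is a two-sided Brownian motion with variance $2$.
\end{itemize}
Then $\hh_\lambda[H](t,\cdot)$ converges in law, locally uniformly and jointly for finitely many $t>0$, to the KPZ fixed point $\hh(t,\cdot)$ started from $\hh_0$.
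\end{theorem}

For the KPZ fixed point we refer to \cite{MQR}. We need two of its properties, which involve the stationary Airy$_2$ process $\mathcal A$. If $H(0)$ is the wedge, then $\hh(1,\cdot)$ has the law of $x\mapsto\mathcal A(x)-x^2$. In general, for fixed $x$ and with $\mathcal A$ independent of $\hh_0$,
\begin{equation}\label{eq:variational}
\hh(1,x)\overset{d}{=}\sup_y\big(\hh_0(y)+\mathcal A(y)-(y-x)^2\big).
\end{equation}

\begin{corollary}
Let $h$ be dynamic ASEP with initial states as in Theorem \ref{thm:ACH}(a) and level $\rho=\lambda T-\lambda^{1/3}r$, where $T>0$ and $r\in\R$. Then, in the sense of finite-dimensional distributions,
\[
\hh_\lambda[h](t,x)\ \longrightarrow\ \begin{cases}\hh(t,x)&\text{if }0<t<T,\\ \max\big(\hh(T,x),r\big)&\text{if }t=T.\end{cases}
\]
For $t>T$, the variables $h_{2\lambda^{2/3}x}(2\lambda t/\gamma)-\rho$ are tight.
\end{corollary}
\begin{proof}
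Let $k=O(\lambda^{2/3})$. Since $\hh_0\not\equiv-\infty$, we have $h_k(0)\le C\lambda^{2/3}$. The sequence $j\mapsto q^{-h_j(0)}$ is bounded by $q^{-h_k(0)}(q^{j-k}+q^{k-j})$, which is annihilated by $\D$. By Lemma \ref{lem:linear} and Markov's inequality,
\[
\PP\big(H_k^-(s)>\rho\big)\le2q^{\rho-h_k(0)}\longrightarrow0,
\]
uniformly in $s$. So with probability tending to one, the median in Theorem \ref{thm:median} is $\min(H_k^+,\rho)$. Now apply Theorem \ref{thm:ACH} to $H^+$.
\end{proof}

\section{Stationary measures of dynamic ASEP}\label{sec:stationary}
The stationary measures of ASEP on $\Z$ were classified by Liggett \cite{Li}. In this section we do the same for dynamic ASEP, with $\rho\in\R$ and general capacities. Here one can also say what happens from every initial state.

For $h\in\Om$, both integer sequences $X_k\pm h_k$ are nondecreasing in $k$. Therefore the limits
\[
c_\pm(h)=\lim_{k\to\pm\infty}\zeta(h_k)/e_k
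\]
exist. We have $c_+\neq0$ precisely when, far to the right, all sites are full or all sites are empty. In that case $h$ eventually follows a line $\pm X_k+\text{const}$, and $c_+$ determines this line. The same holds for $c_-$ on the left. We call $c=(c_-,c_+)$ the \emph{type} of $h$. There are countably many types.

\begin{theorem}\label{thm:stationary}
For every type $c$ that occurs in $\Om$, there is a unique stationary probability measure $\mu_c$ concentrated on the states of type $c$. If $h(0)$ has type $c$, then the law of $h(t)$ converges to $\mu_c$. The stationary probability measures on $\Om$ are precisely the mixtures of the $\mu_c$.
\end{theorem}
\begin{proof}
The function $q^{X_k}/e_k$ is harmonic for the walk $\xi$, and it decreases strictly from $1$ to $0$. By martingale convergence, $|\xi_t|\to\infty$ almost surely. By optional stopping, the probability that the walk ever visits a given point tends to $0$ as its starting point tends to $\pm\infty$.

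Let $h$ and $h'$ be two copies of the process in the basic coupling. Both stay between the copies started from $\min(h(0),h'(0))$ and $\max(h(0),h'(0))$. So \eqref{eq:zetastep}, \eqref{eq:walk} and Lemma \ref{lem:linear} give
\begin{equation}\label{eq:contraction}
2\gamma\,\PP\big(h_k(t)\neq h'_k(t)\big)\le e_k\,\E_k\big[\Delta_{\xi_t}\big],\qquad \Delta_j=\E\big|\zeta(h_j(0))-\zeta(h'_j(0))\big|/e_j.
\end{equation}
The initial states may be random here. If $\Delta$ is bounded and vanishes at $\pm\infty$, the right-hand side tends to $0$ as $t\to\infty$. In particular, this is so for two deterministic states of the same type.

Now fix $h(0)$. We claim that
\[
\Delta_j^*=\sup_{s\ge0}\ \E\big|\zeta(h_j(s))-\zeta(h_j(0))\big|/e_j
\]
is bounded and vanishes at $\pm\infty$. Fix $j$, put $x=h_j(0)$, and let $g$ start from $g_k(0)=x+|X_k-X_j|$. The two lines $x\pm(X_k-X_j)$ are states in which no jump is possible, so $g(s)\ge g(0)$ by Lemma \ref{lem:monotone}. Also $g(s)\ge h(s)$. Moreover,
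\[
\zeta(g_k(0))\ge-q^{\rho-x}\big(q^{X_k-X_j}+q^{X_j-X_k}\big),
\]
and $\D$ annihilates the right-hand side. Hence
\[
\E\big(\zeta(x)-\zeta(h_j(s))\big)_+\le\zeta(x)-\E\,\zeta(g_j(s))\le\zeta(x)+2q^{\rho-x}=f_\rho(x).
\]
By reflection the same bound holds for the negative part. Thus
\[
\Delta_j^*\le2f_\rho(x)/e_j\le\big(2|\zeta(h_j(0))|+4\big)/e_j.
\]
This shows that $\Delta^*$ is bounded, and that it vanishes at $+\infty$ if $c_+=0$. If $c_+\ne0$, then $h(0)$ lies on one side of the line that it eventually follows, and so does $h(s)$. For large $j$, the difference $\zeta(h_j(s))-\zeta(h_j(0))$ therefore has a fixed sign. With $\phi_j=\zeta(h_j(0))/e_j$, we get
\[
\Delta^*_j=\sup_{s\ge0}\big|\E_j[\phi_{\xi_s}]-\phi_j\big|.
\]
This tends to $0$, since $\phi$ is bounded, $\phi_j\to c_+$, and a walk started far to the right stays far to the right with high probability. The same argument works at $-\infty$, which proves the claim.

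Apply \eqref{eq:contraction} with $h'(0)$ distributed as $h(s)$. By the claim, the laws of $h(t)$ and $h(t+s)$ on any finite set of bonds are close in total variation for large $t$, uniformly in $s$. Hence the law of $h(t)$ converges to a probability measure $\mu$. It is stationary, because the process is Feller by construction. It depends only on the type of $h(0)$ by \eqref{eq:contraction}. By Fatou's lemma, the $\mu$-mean of $|\zeta(h_j)/e_j-\phi_j|$ is at most $\Delta_j^*$, so $\mu$ is concentrated on states of that type. Finally, if $\nu$ is stationary, then starting from $\nu$ and letting $t\to\infty$ gives $\nu=\sum_c\nu(\text{type }c)\,\mu_c$.
\end{proof}

\begin{remark}
For capacity one, $\mu_{(0,0)}$ is the stationary measure of \cite{BC}, since under that measure the heights are tight. It attracts every initial state with infinitely many particles and holes on both sides, whatever their densities. This is in line with the simulations reported in \cite{GWdyn}.
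\end{remark}

\section{Application: cutoff and the GOE Tracy--Widom distribution}\label{sec:cutoff}
In this section all capacities are equal to $N$. We take $\rho=Nn$, freeze the bonds $|k|\ge n$, and consider dynamic ASEP on
\[
\Om^{(n)}=\big\{h\in\Om_0:\ h_k=N|k|\text{ for }|k|\ge n\big\}.
\]
This is a half-filled segment of $2n$ sites with both ends at the level $\rho$. The chain is irreducible, and on $[-n,n]$ it is symmetric under $h\mapsto2\rho-h$. Let $\pi_n$ be its stationary measure and
\[
d_n(t)=\max_{h(0)\in\Om^{(n)}}\big\|\PP(h(t)\in\cdot\,)-\pi_n\big\|_{\mathrm{TV}}.
\]
We will express $d_n$ in terms of
\[
M(t)=\min_{k\in\Z}H_k(t),
\]
where $H$ is the process with level $\infty$ on all of $\Z$, started from the wedge. Put $\ell=2\lceil\log^2n\rceil$ and $c=1/(4\bar r)$.

\begin{proposition}\label{prop:reduction}
Fix $T>0$. Uniformly for $t\le Tn$, as $n\to\infty$,
\begin{align}
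d_n(t)&\ge\PP\big(M(t)<\rho-4\ell\big)-o(1),\label{eq:lower}\\
d_n(t+\log^3n)&\le\PP\big(M(t)<\rho\big)+\PP\big(M(t+cn)<\rho\big)+o(1).\label{eq:upper}
\end{align}
\end{proposition}
\begin{proof}
Write $\|h\|=\max_{|k|\le n}|h_k-\rho|$. Let $h^\vee$ be the process on the segment and $g$ the process with level $\rho$ on $\Z$, both started from the wedge, in the basic coupling. Since $\La$ fixes the wedge, Theorem \ref{thm:intertwining} shows that the laws of $h^\vee(t)$ and $g(t)$ are mixtures of measures $\La(H,\cdot)$. By \eqref{eq:tail}, for $|k|\le n$ and all $t$,
\begin{equation}\label{eq:nothigh}
\PP\big(h_k^\vee(t)>\rho+\ell\big)\le7q^{\ell-1},\qquad\PP\big(g_k(t)>\rho+\ell\big)\le7q^{\ell-1}.
\end{equation}
Letting $t\to\infty$ in the first bound and using the symmetry gives
\begin{equation}\label{eq:flat}
\pi_n\big(\|h\|>\ell\big)=o(1).
\end{equation}

Use the second bound at $k=\pm n$ for all integer times up to $(T+c)n$. With probability $1-o(1)$, no unit time interval in this range contains more than $\ell/2$ Poisson points at these two bonds. Hence, with probability $1-o(1)$, we have $\rho\le g_{\pm n}(t)\le\rho+2\ell$ for all $t\le(T+c)n$. Now $h^\vee+2\ell$ is a process with level $\rho+2\ell$. So on this event, Lemma \ref{lem:monotone} gives
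\[
h^\vee(t)\le g(t)\le h^\vee(t)+2\ell\qquad\text{on }[-n,n].
\]
For fixed $t$, Theorem \ref{thm:intertwining} allows us to couple $g(t)$ with $H(t)$ such that its conditional law is $\La(H(t),\cdot)$. By \eqref{eq:tail}, with probability $1-o(1)$ we then have $|g_k(t)-\min(H_k(t),\rho)|\le\ell$ for all $|k|\le n$. Since $H_k(t)>\rho$ for $|k|>n$, we conclude that
\begin{equation}\label{eq:minimum}
\Big|\min_{|k|\le n}h_k^\vee(t)-\min\big(M(t),\rho\big)\Big|\le3\ell
\end{equation}
with probability $1-o(1)$, uniformly in $t\le(T+c)n$. Together with \eqref{eq:flat}, this proves \eqref{eq:lower}.

Next, let $h(0)\in\Om^{(n)}$ be arbitrary. By symmetry we may assume $h_0(0)\le\rho$. Since $h(t)\ge h^\vee(t)$, \eqref{eq:minimum} gives
\[
\PP\Big(\min_{|k|\le n}h_k(t)<\rho-3\ell\Big)\le\PP\big(M(t)<\rho\big)+o(1).
\]
The reflected process $\bar h=2\rho-h$ satisfies $\bar h_k(0)\ge N\max(|k|,n-|k|)$. Starting from the wedge, a bond $k\neq0$ can only move after its neighbour on the side of the origin has moved up. So with probability $1-o(1)$, the state $h^\vee(cn)$ agrees with the wedge for $|k|\ge\lfloor n/2\rfloor$, and then it lies below $\bar h(0)$. By Lemma \ref{lem:monotone} and \eqref{eq:minimum},
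\[
\PP\Big(\min_{|k|\le n}\bar h_k(t)<\rho-3\ell\Big)\le\PP\big(M(t+cn)<\rho\big)+o(1).
\]
Hence $\PP(\|h(t)\|>3\ell)$ is bounded by the right-hand side of \eqref{eq:upper}.

By \eqref{eq:flat}, it remains to show that two states with $\|\cdot\|\le3\ell$ couple within time $\log^3n$ with probability $1-o(1)$. For this we use Wilson's contraction argument \cite{Wi}. Let $h'\le h''$ be the processes started from the minimum and the maximum of the two states, and put
\[
w_k(s)=\E\big[\zeta(h'_k(s))-\zeta(h''_k(s))\big]\ge0.
\]
Then $w_{\pm n}=0$, so Lemma \ref{lem:linear} gives $\partial_s\sum_kw_k\le-\theta\sum_kw_k$, where $\theta=[2N]-2[N]>0$. By \eqref{eq:zetastep},
\[
2\gamma\,\PP\big(h'(s)\ne h''(s)\big)\le4n\,q^{-3\ell}e^{-\theta s},
\]
which tends to $0$ for $s=\log^3n$.
\end{proof}

We are left with a question about the ordinary ASEP.

\begin{lemma}\label{lem:M}
\begin{itemize}
\item[(i)] For every $N$ there is a constant $\kappa_N\in(0,\infty)$ such that $M(t)/t\to\kappa_N$ in probability.
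\item[(ii)] If $N=1$, then for all $s\in\R$,
\[
\lim_{\lambda\to\infty}\PP\big(M(2\lambda/\gamma)\ge\lambda-s\lambda^{1/3}\big)=F_{\mathrm{GOE}}(2^{2/3}s).
\]
\end{itemize}
\end{lemma}
\begin{proof}
(i) The state $H(t)$ lies below the translate of the wedge whose tip is at a minimum of $H(t)$. By the Markov property and Lemma \ref{lem:monotone}, $M(t+s)$ is therefore stochastically dominated by the sum of independent copies of $M(t)$ and $M(s)$. Also $0\le M(t)\le H_0(t)$, so that $\E M(t)\le2\bar rt$. Let $\kappa_N=\inf_{t>0}\E M(t)/t$. The law of large numbers gives $\E(M(t)/t-\kappa_N)_+\to0$. Since $\E M(t)/t\ge\kappa_N$, it follows that $M(t)/t\to\kappa_N$ in $L^1$. By Lemma \ref{lem:linear},
\[
\E\,q^{M(t)}\le\sum_k\E\,q^{H_k(t)}=e^{-\theta t}\sum_kq^{N|k|},
\]
so $\kappa_N>0$.

(ii) Write $\hh_\lambda(x)=\hh_\lambda[H](1,x)$. The event in (ii) is $\{\sup_x\hh_\lambda(x)\le s\}$. By Johansson's identity \cite{Jo}, in the normalization of \cite{CQR},
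\[
\PP\Big(\sup_x\big(\mathcal A(x)-x^2\big)\le s\Big)=F_{\mathrm{GOE}}(2^{2/3}s).
\]
Theorem \ref{thm:ACH} gives the convergence of the supremum over any bounded interval. By the symmetry $x\mapsto-x$, it suffices to prove that
\begin{equation}\label{eq:localization}
\lim_{m\to\infty}\limsup_{\lambda\to\infty}\ \PP\Big(\sup_{x\ge m}\hh_\lambda(x)>2-m^2/2\Big)=0.
\end{equation}
We compare with a stationary process, as in \cite{CP}. Let $H'$ be as in Theorem \ref{thm:ACH}(b) and write $\hh'_\lambda(x)=\hh_\lambda[H'](1,x)$. Since $H'(0)$ lies below the wedge, we have $\hh_\lambda\le\hh'_\lambda$ in the basic coupling. By \eqref{eq:variational}, $\hh'_\lambda(m)$ converges in law to $S-m^2$, where
\[
S=\sup_y\big(\beta(y)+\mathcal A(y)-y^2\big)
\]
is finite and does not depend on $m$. Bernoulli measures are stationary for ASEP, so at any time the steps of $H'$ are independent with mean $u=m\lambda^{-1/3}$. The probability that such a walk ever drops by $\lambda^{1/3}$ to the right of a given point is at most
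\[
\Big(\frac{1-u}{1+u}\Big)^{\lambda^{1/3}}\le e^{-2m}.
\]
Hence the upper limit in \eqref{eq:localization} is at most $\PP(S\ge m^2/2)+e^{-2m}$, which tends to $0$.
\end{proof}

Combining Proposition \ref{prop:reduction} and Lemma \ref{lem:M}, we obtain cutoff and its profile.

\begin{theorem}\label{thm:cutoff}
For every capacity $N$, dynamic ASEP on $\Om^{(n)}$ has cutoff at time $Nn/\kappa_N$:
\[
\lim_{n\to\infty}d_n\big(sNn/\kappa_N\big)=\begin{cases}1&\text{if }0<s<1,\\ 0&\text{if }s>1.\end{cases}
\]
For $N=1$ we have $\kappa_1=\gamma/2$, and for all $s\in\R$,
\[
\lim_{n\to\infty}d_n\Big(\frac{2(n+sn^{1/3})}{\gamma}\Big)=1-F_{\mathrm{GOE}}(2^{2/3}s).
\]
\end{theorem}
\begin{proof}
The first statement follows from \eqref{eq:lower}, \eqref{eq:upper} and Lemma \ref{lem:M}(i). Let $N=1$. Lemma \ref{lem:M}(ii) gives $\kappa_1=\gamma/2$. For $t=2(n+sn^{1/3})/\gamma+O(\log^3n)$, the same lemma and the continuity of $F_{\mathrm{GOE}}$ show that $\PP(M(t)<n-4\ell)$ and $\PP(M(t)<n)$ both tend to $1-F_{\mathrm{GOE}}(2^{2/3}s)$, while $\PP(M(t+cn)<n)$ tends to $0$. Now apply \eqref{eq:lower} and \eqref{eq:upper} once more.
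\end{proof}

\begin{remark}
For $N\ge2$ we do not determine $\kappa_N$ or the cutoff profile. Proposition \ref{prop:reduction} reduces both questions to the non-dynamic process of \cite{CGRS}.
\end{remark}

\end{document}
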